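\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cu}{\mathcal{K}}
\newcommand{\ca}{\mathcal{K}_0}
\newcommand{\co}{\mathcal{K}_{\mathrm{reg}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Classification of centro-affine invariants]
{A Classification of Centro-Affine Invariants of Smooth Convex Bodies}
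\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all smooth $SL(n)$-invariant valuations on smooth convex
bodies of positive curvature, however many derivatives they involve.
Besides constants and integrals of centro-affine differential invariants,
there are new invariants, one for each partition of $n$ into distinct parts
$5,9,13,\dots$. They are not integrals of any local invariant, as they
distinguish families of bodies whose boundaries can be cut into the same
pieces. We obtain the equi-affine classification as well.
\end{abstract}

\maketitle

\section{Introduction}

Since Lutwak introduced the $L_p$ affine surface areas \cite{Lutwak}, the
$SL(n)$-invariants of convex bodies containing the origin have been a
central subject of convex geometry. The basic examples, such as the volume,
the volume of the polar body and the affine surface areas, are valuations.
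The problem of listing all invariant valuations goes back to Blaschke
\cite{Blaschke}.

For valuations which are defined on all convex bodies and are upper
semicontinuous in the Hausdorff metric, this problem is solved. Ludwig and
Reitzner proved that the equi-affine ones are combinations of a constant,
the volume and the affine surface area \cite{LR1}. They later characterized
the $L_\phi$ affine surface areas $\int\phi(\ca)\,d\mu_{cK}$, where $\ca$ is
the centro-affine curvature and $\mu_{cK}$ the cone measure \cite{LR2}.
Haberl and Parapatits completed the centro-affine classification \cite{HP},
and Ludwig found lower semicontinuous counterparts of these areas
\cite{Ludwig}. None of these functionals sees more than two derivatives of
the boundary.

Smooth bodies have many more invariants. Stancu \cite{Stancu} began their
study by differentiating the volume along centro-affine curvature flows. She
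obtained valuations $\Omega_{k,p}$ which contain derivatives of the
curvature and lie outside the classifications above. Like the classical
examples, each is the integral of a differential invariant. This raises two
questions. What are all the centro-affine valuations of smooth convex
bodies? Is each of them, up to a constant, the integral of a local
invariant?

We answer the first question for valuations that depend smoothly on the
body. The answer to the second is yes for $n\le4$, no for $n=5$, and no for
every $n>40$. The missing invariants arise as follows. The centered
osculating ellipsoids of a body $K\subset\R^n$ form an $(n-1)$-sphere in the
space of ellipsoids. Fill this sphere with a ball, and integrate over the
ball a closed invariant $n$-form. In this way every partition $I$ of $n$
into distinct parts $5,9,13,\dots$ gives a number $\Theta_I(K)$. Our main
result, Theorem \ref{thm:main}, says that the smooth $SL(n)$-invariant
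valuations are exactly the functionals
\[
\Phi(K)=c_0+\int F(\ca,C,\nabla C,\dots,\nabla^{l}C)\,d\mu_{cK}
+\sum_I c_I\,\Theta_I(K),
\]
where $C$ is the centro-affine cubic form, and that $\Phi$ determines the
coefficients $c_I$. We assume no integral representation, homogeneity or
semicontinuity. We do use the smoothness of $\Phi$, and we do not classify
valuations that are merely continuous.

Several tools come from outside convexity. We use the variational bicomplex
\cite{Anderson}. The principle that invariant de Rham cohomology obstructs
the existence of invariant Lagrangians, and its proof by means of an
invariant connection, are due to Anderson and Pohjanpelto
\cite{Anderson,AP}; see also \cite{TV}. Integrals over fillings are known in
physics as Wess--Zumino terms \cite{Witten,DW}, and the forms that we
integrate are those of Borel \cite{Borel74}. Brouder, Dang, Laurent-Gengoux
and Rejzner \cite{BDLR} characterize local functionals by additivity
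together with a smoothness assumption on the gradient. Here the smoothness
of the gradient is deduced from invariance. To our knowledge, neither the
classification nor the invariants $\Theta_I$ of convex bodies have appeared
before.

In the next section we prove that the first variation of a smooth invariant
valuation is a differential operator. The third section introduces the
invariants $\Theta_I$. The fourth contains the classification, its
consequences for centro-affine flows, and its equi-affine version. The final
section interprets the $\Theta_I$ geometrically, in terms of dissections of
boundaries.

\section{Smooth Valuations: Locality of the First Variation}

Let $n\ge2$ and $m=n-1$, and orient $S=\mathbb{S}^{n-1}$ as the boundary of
the unit ball $B$. We write $\co$ for the class of convex bodies in $\R^n$
with the origin in the interior and with $C^\infty$ boundary of positive
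Gauss curvature $\cu$. A body $K$ is identified with its support function
$h=h_K$, for which we refer to \cite{Schneider}. Support functions and their
variations are extended to $\R^n\setminus\{0\}$ with degree one, and $D$
denotes differentiation in $\R^n$. The boundary point with outer normal $u$
is $X_K(u)=Dh(u)$, and
\[
\ca=\cu\,h^{-n-1},\qquad d\mu_{cK}=h\,\cu^{-1}d\mu_S,
\]
where $\mu_S$ is the spherical Lebesgue measure. For $k\ge2$, let $\cU_k$ be
the open convex cone of all $h\in C^k(S)$ such that, at every $u\in S$,
\begin{equation}\label{eq:adm}
h(u)>0,\qquad D^2h(u)\ \text{is positive definite on }u^\perp .
\end{equation}
Thus $\co=\cU_k\cap C^\infty(S)$.

\begin{definition}
A function $\Phi:\co\to\R$ is a \emph{valuation} if
\[
\Phi(K\cup L)+\Phi(K\cap L)=\Phi(K)+\Phi(L)
\]
whenever all four bodies belong to $\co$. It is \emph{smooth} if, for some
$k$, it extends to an infinitely Fr\'echet differentiable function on
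$\cU_k$. Fr\'echet derivatives are denoted by $\delta$.
\end{definition}

A matrix $A\in GL(n)$ acts on functions by $(A\cdot f)(x)=f(A^Tx)$, so that
$h_{AK}=A\cdot h_K$. It acts on $S$ by $A\cdot u=A^{-T}u/|A^{-T}u|$. The
positive definite matrix
\begin{equation}\label{eq:Q}
Q_K(u)=D^2(h^2/2)(u)=h\,D^2h+Dh\otimes Dh
\end{equation}
satisfies
\begin{equation}\label{eq:Qeq}
Q_{AK}(A\cdot u)=A\,Q_K(u)\,A^T,\qquad \det Q_K=1/\ca .
\end{equation}
By Euler's relation, $x\mapsto(Q_K(u)x\cdot x)^{1/2}$ has the same $2$-jet
at $u$ as $h$. It is the support function of the \emph{centered osculating
ellipsoid}.

For $r\ge2$, let $J^r\to S$ be the bundle of $r$-jets $j^r_uh$ of functions
satisfying \eqref{eq:adm} at $u$. Its fibers are open convex cones, and
$GL(n)$ maps fibers linearly to fibers. We will use the following fact. If
$f$ is smooth with $j^l_uf=0$, and $\chi_\varepsilon$ is a standard cutoff
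at scale $\varepsilon$ which equals one near $u$, then
\begin{equation}\label{eq:cut}
\|\chi_\varepsilon f\|_{C^l}\to0\qquad(\varepsilon\to0).
\end{equation}
In particular, every point of $J^r$ is the jet of a body in $\co$: add to
the support function of its osculating ellipsoid a suitable
$\chi_\varepsilon f$ with $j^2_uf=0$.

\begin{theorem}\label{thm:local}
\textup{(i)} For each $\Lambda\in C^\infty(J^r)$, the functional
$h\mapsto\int_S\Lambda(j^rh)\,d\mu_S$ is a smooth valuation.

\textup{(ii)} If $\Phi$ is a smooth $SO(n)$-invariant valuation, there are
$r$ and $\cE\in C^\infty(J^r)$ such that
\begin{equation}\label{eq:E}
\delta\Phi(h)f=\int_S\cE(j^rh)\,f\,d\mu_S,
\qquad h\in\co,\quad f\in C^\infty(S).
\end{equation}
\end{theorem}

\begin{remark}
By (i), the volume, the polar volume, all $L_p$ affine surface areas, the
$L_\phi$ affine surface areas with $\phi$ smooth on $(0,\infty)$, and all
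$\Omega_{k,p}$ are smooth valuations.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:local}]
(i) The functional is smooth on $\cU_r$, because composition with a smooth
function is a smooth operation on continuous maps with compact domain. If
$K\cup L$ is convex, then $h_{K\cup L}=\max(h_K,h_L)$ and
$h_{K\cap L}=\min(h_K,h_L)$. The points at which $h_K\ne h_L$, or near which
$h_K\equiv h_L$, are dense in $S$. At such a point the germs of the maximum
and the minimum are those of $h_K$ and $h_L$, in some order. So the
valuation identity holds for the integrands on a dense set, and by
continuity everywhere.

(ii) We first show that
\begin{equation}\label{eq:disj}
\delta^2\Phi(h)(f_1,f_2)=0
\end{equation}
if $h\in\co$ and $f_1,f_2\in C^\infty(S)$ have disjoint supports. Writing
each $f_i$ as a difference of functions with slightly larger supports, we
may assume $f_i\ge0$. For small $s,t\ge0$, let $K,L,N\in\co$ have support
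functions $h+sf_1$, $h+tf_2$ and $h+sf_1+tf_2$. Then
$\min(h_K,h_L)=h$, so $h_{K\cap L}=h$, and $\max(h_K,h_L)=h_N$.

We claim that $N=K\cup L$. Suppose $x\in N\setminus(K\cup L)$. The sets
$\{u:x\cdot u>h_K(u)\}$ and $\{u:x\cdot u>h_L(u)\}$ are then open, nonempty
and disjoint. Their union is the convex cone $\{u:x\cdot u>h(u)\}$, which is
connected, a contradiction. Therefore
\[
\Phi(h+sf_1+tf_2)+\Phi(h)=\Phi(h+sf_1)+\Phi(h+tf_2),
\]
and \eqref{eq:disj} follows by differentiation.

Next we show that the distribution $T(h)=\delta\Phi(h)$ is a function. The
map $T:\cU_k\to C^k(S)^*$ is smooth and commutes with rotations. Let $Y$ be
one of the rotation fields $x_i\partial_j-x_j\partial_i$, $i<j$.
Differentiating the equivariance of $T$ and of its derivatives gives, for
smooth arguments and in the sense of distributions,
\begin{multline*}
Y\big[\delta^jT(h)(f_1,\dots,f_j)\big]
=\delta^{j+1}T(h)(Yh,f_1,\dots,f_j)\\
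+\sum_{i=1}^j\delta^jT(h)(f_1,\dots,Yf_i,\dots,f_j).
\end{multline*}
The spherical Laplacian $\Delta$ is the sum of the squares of these fields.
Put $a=k+n$ and $r=k+2a$. Then $(1-\Delta)^aT(h)$ is a fixed linear
combination of terms $\delta^jT(h)(P_1h,\dots,P_jh)$, where the $P_i$ are
linear differential operators of order at most $2a$. This expression defines
a smooth map $\cU_r\to C^k(S)^*$. By the Sobolev embedding,
$C^k(S)^*\subset H^{-a}(S)$, and $(1-\Delta)^{-a}$ maps $H^{-a}(S)$
continuously to $H^a(S)\subset C(S)$. Hence there is a smooth map
$E:\cU_r\to C(S)$ with $\delta\Phi(h)f=\int E(h)f\,d\mu_S$ for $h\in\co$.

If $h_0,h_1\in\co$ agree on an open set, then $E(h_0)=E(h_1)$ on that set,
by \eqref{eq:disj} applied along the segment from $h_0$ to $h_1$. If only
$j^r_uh_0=j^r_uh_1$, apply this to $h_1$ and
$h_0+\chi_\varepsilon(h_1-h_0)$. The latter tends to $h_0$ in $C^r$ by
\eqref{eq:cut}, so $E(h_0)(u)=E(h_1)(u)$. Thus $E(h)(u)=\cE(j^r_uh)$ for a
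rotation invariant function $\cE$ on $J^r$.

Finally, fix $h$ and $u$, and choose smooth $f_i$ whose $r$-jets at $u$ form
a basis. For $R\in SO(n)$ and small $t$, the map
$(R,t)\mapsto R\cdot j^r_u(h+\sum t_if_i)$ is a submersion into $J^r$. Its
composition with $\cE$ is the smooth function $E(h+\sum t_if_i)(u)$. Hence
$\cE$ is smooth.
\end{proof}

\section{Osculating Ellipsoids and Secondary Invariants}

Let $\cP$ be the cone of positive definite $n\times n$ matrices, with the
action $Q\mapsto AQA^T$. Let $\cP_1=SL(n)/SO(n)$ consist of those of
determinant one. Consider the matrix of $1$-forms $\vartheta=Q^{-1}dQ$ and
the $GL(n)$-invariant forms
\[
\omega_j=\tr(\vartheta^j),\qquad j=5,9,13,\dots
\]
They are closed, since $d\vartheta=-\vartheta^2$ and
$\tr\vartheta^{2i}=0$ for $i\ge1$. Multiplying $Q$ by a function
$e^\varphi$ adds $d\varphi\,\Id$ to $\vartheta$, and this changes neither
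$\vartheta^2$ nor $\omega_j$. So $\omega_j$ is pulled back from $\cP_1$ by
the map $Q\mapsto\hat Q=Q/(\det Q)^{1/n}$.

Let $\cI_n$ be the family of subsets of $\{5,9,13,\dots\}$ with sum $n$. For
$I=\{j_1<\dots<j_l\}\in\cI_n$, put
$\omega_I=\omega_{j_1}\wedge\dots\wedge\omega_{j_l}$. Since $\cP_1$ is
diffeomorphic to a Euclidean space, $\omega_I=d\beta_I$ for some $m$-form
$\beta_I$ on $\cP_1$.

\begin{definition}
The \emph{secondary invariants} of $K\in\co$ are
\begin{equation}\label{eq:Theta}
\Theta_I(K)=\int_S\hat Q_K^*\beta_I=\int_B\tilde Q^*\omega_I,
\qquad I\in\cI_n,
\end{equation}
where $\tilde Q:B\to\cP$ is any smooth extension of $Q_K$.
\end{definition}

The two integrals agree by Stokes' theorem, so they depend on neither
$\beta_I$ nor $\tilde Q$. The first example occurs in $\R^5$. With
$Q_t=(1-t)\Id+tQ_K$ and $d$ the differential on $S$, it is
\[
\Theta_{\{5\}}(K)=5\int_0^1\!\!\int_S
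\tr\big[Q_t^{-1}(Q_K-\Id)\,(Q_t^{-1}dQ_t)^4\big]\,dt .
\]

\begin{proposition}\label{prop:Theta}
Each $\Theta_I$ is a smooth valuation. For $A\in GL(n)$ and $K\in\co$,
\[
\Theta_I(AK)=\sgn(\det A)\,\Theta_I(K),\qquad
\Theta_I(K^\circ)=(-1)^n\,\Theta_I(K).
\]
\end{proposition}

\begin{proof}
The first integrand in \eqref{eq:Theta} is a smooth function of $j^3h$, so
Theorem \ref{thm:local}(i) applies. The first formula follows from
\eqref{eq:Qeq}, the invariance of $\omega_I$, and the fact that
$u\mapsto A\cdot u$ has degree $\sgn(\det A)$.

The function $h_{K^\circ}^2/2$ is the Legendre transform of $h_K^2/2$. Hence
$Q_{K^\circ}(X_K/|X_K|)=Q_K^{-1}$, and $X_K/|X_K|$ is an orientation
preserving diffeomorphism of $S$. Inversion replaces $\vartheta$ by
$-Q\vartheta Q^{-1}$, and thus $\omega_j$ by $-\omega_j$. The number of
elements of $I$ has the parity of $n$, which gives the second formula.
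\end{proof}

It is not yet clear that $\Theta_I\not\equiv0$. This will follow from the
classical description of the $SL(n)$-invariant forms on $\cP_1$, which we
recall from \cite{Borel53,Borel74,GHV}. These forms are closed, and after
complexification their algebra is the cohomology algebra of
$M=SU(n)/SO(n)$.
\begin{itemize}
\item For odd $n$, it is the exterior algebra on
$\omega_5,\omega_9,\dots,\omega_{2n-1}$.
\item For even $n$, it is a free module with basis $1,e$ over the exterior
algebra on $\omega_5,\omega_9,\dots,\omega_{2n-3}$. Here $e$ has degree $n$
and corresponds to the Euler class of the sphere bundle
$M'=SU(n)/SO(n-1)\to M$.
\end{itemize}
For odd $n$, the real Euler class of this bundle is zero. We write
$H^*_{\mathrm{inv}}$ for the cohomology of a complex of invariant forms.

\begin{lemma}\label{lem:coh}
The classes of the $\omega_I$, $I\in\cI_n$, form a basis of
$H^n_{\mathrm{inv}}(S\times\cP_1)$. If $n$ is even, every class in
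$H^{n-1}_{\mathrm{inv}}(S\times\cP_1)$ is pulled back from $\cP_1$.
\end{lemma}

\begin{proof}
We have $S\times\cP_1=SL(n)/SO(n-1)$. Its invariant forms are the relative
Lie algebra cochains of $(\mathfrak{sl}_n,\mathfrak{so}_{n-1})$. After
complexification they coincide with those of
$(\mathfrak{su}_n,\mathfrak{so}_{n-1})$, which compute $H^*(M')$ \cite{CE}.
This identification is compatible with the projections to $\cP_1$ and $M$.
The Gysin sequence contains
\begin{gather*}
H^0(M)\xrightarrow{\,e\,}H^n(M)\to H^n(M')\to H^1(M)=0,\\
H^{n-1}(M)\to H^{n-1}(M')\to H^0(M)\xrightarrow{\,e\,}H^n(M).
\end{gather*}
The first line identifies $H^n(M')$ with the quotient of $H^n(M)$ by the
multiples of $e$, and the $\omega_I$ form a basis of this quotient. For even
$n$ the last map in the second line is injective, so the first map in that
line is onto.
\end{proof}

\section{Classification of Centro-affine and Equi-affine Invariants}

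A \emph{centro-affine differential invariant} is a smooth $SL(n)$-invariant
function $F$ on some $J^r$. We call $K\mapsto\int_SF(j^rh_K)\,d\mu_{cK}$ an
\emph{integral invariant}. We now state the main result.

\begin{theorem}\label{thm:main}
A function $\Phi:\co\to\R$ is a smooth $SL(n)$-invariant valuation if and
only if there are a centro-affine differential invariant $F$ and real
numbers $c_0$ and $c_I$ such that, for all $K\in\co$,
\begin{equation}\label{eq:main}
\Phi(K)=c_0+\int_SF(j^rh_K)\,d\mu_{cK}+\sum_{I\in\cI_n}c_I\,\Theta_I(K).
\end{equation}
The numbers $c_I$ are determined by $\Phi$. For even $n$, so is $c_0$. For
odd $n$, constants are integral invariants and one may take $c_0=0$.
\end{theorem}

\begin{remark}
The differential invariants have the following explicit form. The tensors
$g=D^2h/h$ and $C=D^3(h^2/2)/h^2$ are dilation invariant and annihilate the
radial direction, so they descend equivariantly to $S$. They are the
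centro-affine metric and, up to a constant factor, the cubic form. Let
$\nabla$ be the Levi-Civita connection of $g$. Then the differential
invariants on $J^r$ are the expressions
$F(\ca,C,\nabla C,\dots,\nabla^{r-3}C)$, with $F$ a smooth $SO(m)$-invariant
function of the components in a positive $g$-orthonormal frame.

Indeed, these expressions are invariant. Conversely, $SL(n)$ moves any jet,
uniquely up to $SO(m)$, to one with $u=e_n$ and $Q=\rho^2\Id$. Such jets are
parametrized by $\rho>0$ and the derivative tensors $h^{(j)}$,
$3\le j\le r$, of $y\mapsto h(y,1)$ at $0$. We have $\ca=\rho^{-2n}$, and
the symmetrization of $\nabla^{j-3}C$ is $h^{(j)}/\rho$ plus a smooth
function of $\rho,h^{(3)},\dots,h^{(j-1)}$. So $\ca$ and these
symmetrizations are global $SO(m)$-equivariant coordinates on the normalized
jets.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The right side of \eqref{eq:main} is a smooth invariant valuation by Theorem
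\ref{thm:local}(i) and Proposition \ref{prop:Theta}. For odd $n$, the
Gauss--Bonnet--Chern formula for $g$ on the even-dimensional sphere $S$
shows that constants are integral invariants.

For the remaining assertions we recall the variational bicomplex
\cite{Anderson}. Let $\cA$ be the union over $r$ of the spaces of
differential forms on $J^r$. In local coordinates it is generated by the
$du^i$ and the contact forms $\theta_\nu=dh_\nu-h_{\nu i}\,du^i$, where
$\nu$ is a multi-index. Let $\cA^{p,q}$ be spanned by the terms with $q$
contact factors followed by $p$ factors $du^i$. Substituting
$h_\nu=\partial^\nu h$ and $\theta_\nu(f)=\partial^\nu f$ turns
$\alpha\in\cA^{p,q}$ into a $p$-form
\[
\alpha(h;f_1,\dots,f_q)\ \text{ on }S,
\qquad h\in\co,\quad f_i\in C^\infty(S).
\]
It is multilinear and alternating in the $f_i$, and its value at $u$ is a
smooth function of finite jets of the arguments at $u$. Every such
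expression comes from exactly one $\alpha$, since every jet is attained by a
body.

The exterior derivative splits as $d=d_H+d_V$, with
$d_H^2=d_V^2=d_Hd_V+d_Vd_H=0$. Here $d_H:\cA^{p,q}\to\cA^{p+1,q}$ is
$(-1)^q$ times the exterior derivative on $S$, and
$d_V:\cA^{p,q}\to\cA^{p,q+1}$ is the exterior derivative in the variable
$h$. We denote by $\alpha_q$ the component of $\alpha$ with $q$ contact
factors. An $m$-form $\gamma\in\cA$ defines the functional
$\Psi_\gamma(h)=\int_S(j^rh)^*\gamma=\int_S\gamma_0(h)$. Since
$(d\gamma)_1=d_V\gamma_0+d_H\gamma_1$, Stokes' theorem gives
\begin{equation}\label{eq:var}
\delta\Psi_\gamma(h)f=\int_S(d\gamma)_1(h;f).
\end{equation}

The action of $SL(n)$ preserves the bigrading, and $d\mu_{cK}$ is a nowhere
vanishing invariant element of $\cA^{m,0}$. Hence the integral invariants
are exactly the $\Psi_\gamma$ with $\gamma$ invariant. We regard $\omega_I$
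and $\beta_I$ as elements of $\cA$ by pulling back with $\hat Q$, so that
$\Theta_I=\Psi_{\beta_I}$.

We need two lemmas. The first says that integration by parts can be done
invariantly. It is a case of the exactness principle of
\cite{Anderson,AP}, and we include a proof.

\begin{lemma}\label{lem:parts}
Let $q\ge1$ and let $\alpha\in\cA^{p,q}$ be invariant. Assume either that
$p<m$ and $d_H\alpha=0$, or that $p=m$ and $\int_S\alpha=0$ for all
arguments. Then $\alpha=d_H\eta$ for an invariant $\eta\in\cA^{p-1,q}$. For
$p=0$ this means that $\alpha=0$.
\end{lemma}

\begin{proof}
Alternation in the $f_i$ commutes with $d_H$ and with the group action. So
we may work with expressions that are not alternating, and alternate at the
end. We also ignore the sign $(-1)^q$.

The function $z=f_1/h$ transforms as a scalar. We use induction on the order
$s$ of $\alpha$ as a differential operator in $z$. Write
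\[
\alpha=\sigma^{i_1\dots i_s}\nabla_{i_1}\cdots\nabla_{i_s}z
+\text{terms of lower order in }z,
\]
with $\sigma$ symmetric. The symbol
$\sigma(\xi)=\sigma^{i_1\dots i_s}\xi_{i_1}\cdots\xi_{i_s}$ is a polynomial
in $\xi\in T^*S$ with values in $p$-forms. It depends equivariantly on the
jets of $h,f_2,\dots,f_q$. The symbol of order $s+1$ of $d_H\alpha=0$ is
$\xi\wedge\sigma(\xi)$, which therefore vanishes.

Let $s=0$. If $p<m$, then $\xi\wedge\sigma=0$ for all $\xi$ forces
$\sigma=0$. If $p=m$, then $\int_Sz\sigma=0$ for all $z$ forces $\sigma=0$.

Let $s\ge1$, and put
$\kappa=\sum_i\iota_{\partial/\partial u^i}\,\partial/\partial\xi_i$, where
$\iota$ is the interior product. This operator does not depend on the
coordinates. On $p$-forms of degree $s$ in $\xi$,
\[
\kappa(\xi\wedge\sigma)+\xi\wedge\kappa\sigma=(s+m-p)\,\sigma .
\]
Hence $\sigma=\xi\wedge\tau$ with $\tau=\kappa\sigma/(s+m-p)$. The
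expression
$\eta'=\tau^{i_2\dots i_s}\nabla_{i_2}\cdots\nabla_{i_s}z$ is invariant,
because $\nabla$ is equivariant. The difference $\alpha-d_H\eta'$ satisfies
the hypotheses and has order at most $s-1$ in $z$. This completes the
induction.
\end{proof}

\begin{lemma}\label{lem:retract}
The map $(u,\hat Q):J^r\to S\times\cP_1$ induces an isomorphism on
$H^*_{\mathrm{inv}}$ for every $r\ge2$.
\end{lemma}

\begin{proof}
Embed $S\times\cP$ in $J^r$ as the set of jets of centered ellipsoids. Move
each jet linearly, within its fiber, to the jet of its osculating ellipsoid.
Then move $Q$ along $Q/(\det Q)^{t/n}$, $0\le t\le1$. These are smooth
equivariant deformation retractions, so their de Rham homotopy operators
preserve invariant forms.
\end{proof}

\emph{Existence of the representation.} Let $\Phi$ be a smooth invariant
valuation. With $\cE$ as in \eqref{eq:E}, define $\Xi_1\in\cA^{m,1}$ by
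\[
\Xi_1(h;f)=\cE(j^rh)\,f\,d\mu_S .
\]
For $A\in SL(n)$, the form $A^*\Xi_1-\Xi_1$ has order zero in $f$, and its
integral vanishes for every $f$ because $\Phi$ is invariant. So $\Xi_1$ is
invariant. Moreover,
\[
\int_Sd_V\Xi_1(h;f_1,f_2)
=\delta^2\Phi(h)(f_1,f_2)-\delta^2\Phi(h)(f_2,f_1)=0 .
\]
Lemma \ref{lem:parts} gives an invariant $\Xi_2\in\cA^{m-1,2}$ with
$d_V\Xi_1+d_H\Xi_2=0$. Then
$d_Hd_V\Xi_2=-d_Vd_H\Xi_2=d_V^2\Xi_1=0$, so the lemma applies again.
Continuing, we obtain invariant forms $\Xi_q\in\cA^{n-q,q}$ with
\[
d_V\Xi_q+d_H\Xi_{q+1}=0\quad(1\le q<n),\qquad d_V\Xi_n=0,
\]
where the last equation is the case $p=0$ of the lemma. Thus
$\Xi=\Xi_1+\dots+\Xi_n$ is a closed invariant $n$-form on some $J^r$.

By Lemmas \ref{lem:coh} and \ref{lem:retract},
$\Xi=d\gamma+\sum c_I\omega_I$ with $\gamma$ invariant. By \eqref{eq:var},
the functional $\Psi_\gamma+\sum c_I\Theta_I$ has first variation
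$\int_S\Xi_1=\delta\Phi$. Since $\co$ is convex, this functional differs
from $\Phi$ by a constant. This proves \eqref{eq:main}.

\emph{Uniqueness of the coefficients.} Suppose that
$c_0+\Psi_\gamma+\sum c_I\Theta_I\equiv0$ with $\gamma$ invariant. The form
$\Xi=d\gamma+\sum c_I\omega_I$ is closed and invariant, and
$\int_S\Xi_1=0$ by \eqref{eq:var}. Lemma \ref{lem:parts} gives an invariant
$\eta_1\in\cA^{m-1,1}$ with $\Xi_1=d_H\eta_1$. The closed form
$\Xi-d\eta_1$ has only components with $q\ge2$, so its component with $q=2$
is $d_H$-closed. Repeating the argument, we find an invariant form
$\eta=\eta_1+\dots+\eta_m$ with $\Xi=d\eta$. Then
$\sum c_I\omega_I=d(\eta-\gamma)$, and all $c_I$ vanish by Lemmas
\ref{lem:coh} and \ref{lem:retract}.

Now $\gamma-\eta$ is a closed invariant $m$-form, and
$\Psi_{\gamma-\eta}=\Psi_\gamma=-c_0$ because $\eta_0=0$. If $n$ is even,
the same two lemmas show that $\gamma-\eta$ is the sum of an exact form and
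a form pulled back from $\cP_1$. For the unit ball the map $\hat Q_B$ is
constant, so $c_0=-\Psi_{\gamma-\eta}(B)=0$.
\end{proof}

\begin{corollary}
Every smooth $SL(n)$-invariant valuation is an integral invariant plus a
constant if and only if $n$ is one of the nineteen numbers
\[
2,6,10;\qquad 3,7,11,15,19,23;\qquad 4,8,12,\dots,40 .
\]
In every dimension, a smooth valuation that is invariant under all linear
maps of determinant $\pm1$ is an integral invariant plus a constant.
\end{corollary}

\begin{proof}
The sums of $l$ distinct elements of $\{5,9,13,\dots\}$ are the integers
$n\ge l(2l+3)$ with $n\equiv l\pmod 4$. For $l=1,2,3,4$ the thresholds are
$5,14,27,44$, so $\cI_n$ is empty exactly for the listed $n$. For the second
statement, average \eqref{eq:main} over $K$ and a mirror image of $K$. A
reflection takes integral invariants to integral invariants, and it changes
the sign of each $\Theta_I$.
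\end{proof}

The theorem also determines the reach of the method of \cite{Stancu}. The
flows used there have the form $\partial_th=hG$, where $G$ is the
differential invariant $\pm\ca^{p/(n+p)}$.

\begin{corollary}
Let $\Phi$ range over the smooth $SL(n)$-invariant valuations and $G$ over
the centro-affine differential invariants. The derivatives
$\delta\Phi(h)(hG)$ are exactly the integral invariants. In particular, no
nontrivial combination of the $\Theta_I$ is obtained by differentiating such
a valuation, any number of times, along such flows.
\end{corollary}

\begin{proof}
The integrand $\Xi_1(h;hG)$ is an invariant element of $\cA^{m,0}$.
Conversely, $\delta\Vol(h)(hG)=\int_SG\,d\mu_{cK}$. The last assertion
follows from the uniqueness of the $c_I$.
\end{proof}

We end this section with the setting of Blaschke, in which the group is
$SA(n)=SL(n)\ltimes\R^n$. We drop the requirement that bodies contain the
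origin. Accordingly, we drop the condition $h>0$ from the definitions of
$\cU_k$ and $J^r$. An \emph{equi-affine differential invariant} is a smooth
$SA(n)$-invariant function on one of these larger jet spaces.

Let $v=\cu^{1/(n+1)}$, extended with degree one. It is translation
invariant. It transforms under $SL(n)$ as $h$ does, because
$v=h\ca^{1/(n+1)}$ when $h>0$. The affine area element is
$d\Omega_K=v\,\cu^{-1}d\mu_S$. Put
\[
o=Dh-Dv,\qquad Q'=v\,D^2h+Dv\otimes Dv .
\]
At a given $u$, the matrix $Q'$ is \eqref{eq:Q} computed with the origin
moved to $o(u)$, so $\det Q'=v^{n+1}/\cu=1$. Define $\Theta'_I$ by
\eqref{eq:Theta} with $Q'$ in place of $Q_K$.

\begin{theorem}\label{thm:equi}
The smooth $SA(n)$-invariant valuations on smooth convex bodies of positive
curvature are exactly the functionals
\[
\Phi(K)=c_0+c\,\Vol(K)+\int_SF(j^rh_K)\,d\Omega_K
+\sum_{I\in\cI_n}c_I\,\Theta_I'(K),
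\]
where $F$ is an equi-affine differential invariant. The numbers $c$ and
$c_I$, and for even $n$ also $c_0$, are determined by $\Phi$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:local} holds with the same proof, and it shows that these
functionals are smooth valuations. They are invariant because $Q'$ is
equivariant. Lemma \ref{lem:parts} holds for $SA(n)$ if we use $z=f_1/v$ and
the Levi-Civita connection of the Blaschke metric $D^2h/v$. It remains to
compute the invariant cohomology of $J^r$ for $r\ge3$.

The ellipsoid with support function $o\cdot x+(Q'x\cdot x)^{1/2}$ depends
equivariantly on $j^3_uh$ and has the same $2$-jet at $u$ as $h$. If $K$ is
an ellipsoid with the volume of $B$, this construction returns $K$. As in
Lemma \ref{lem:retract}, the linear homotopy therefore retracts $J^r$
equivariantly onto the space $\R^n\times S\times\cP_1$ of triples
$(o,u,Q')$.

Translation invariant forms on this space have coefficients independent of
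$o$. So the invariant complex is the direct sum, over $0\le j\le n$, of the
relative cochain complexes of $(\mathfrak{sl}_n,\mathfrak{so}_{n-1})$ with
coefficients in $\bigwedge^j(\R^n)^*$, shifted in degree by $j$. For $0<j<n$
the Casimir element acts on the coefficients by a nonzero scalar, and the
cohomology vanishes by Wigner's lemma \cite[Chapter I, \S4]{BW}. Hence
$H^{n-1}_{\mathrm{inv}}$ is as in Lemma \ref{lem:coh}, while
$H^n_{\mathrm{inv}}$ gains the one basis element
$do_1\wedge\dots\wedge do_n$.

The maps $o$ and $X=Dh$ from $J^r$ to $\R^n$ are joined by an equivariant
linear homotopy. We may therefore replace the new basis element by
$dX_1\wedge\dots\wedge dX_n$. This form has the primitive
$\gamma=X_1\,dX_2\wedge\dots\wedge dX_n$, for which $\Psi_\gamma=\Vol$. The
existence and uniqueness arguments of Theorem \ref{thm:main} now apply
unchanged.
\end{proof}

Thus the $\Theta_I$ arise in the same way as the volume does in equi-affine
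geometry. Each is invariant, and each is a boundary integral, but its
integrand cannot be chosen invariant.

\section{Geometric Interpretation of the Secondary Invariants}

By Theorem \ref{thm:main}, $\Theta_I$ is not the integral of a smooth
invariant of finite order. We now prove that it cannot be computed from
local data at all.

A \emph{patch} of $\partial K$ is a set $X_K(\sigma)$, where $\sigma$ is a
spherical $m$-simplex. Consider two finite families of bodies in $\co$, with
repetitions allowed. We say that they have \emph{equidecomposable
boundaries} if the boundaries in the first family can be dissected into
patches $P_1,\dots,P_N$, and those in the second into patches
$A_1P_1,\dots,A_NP_N$, with $A_i\in SL(n)$.

\begin{theorem}\label{thm:dissect}
Let $\Theta=\sum c_I\Theta_I$, where not all $c_I$ are zero. There are
finite families $(K_i)$ and $(L_j)$ in $\co$ with equidecomposable
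boundaries such that
\[
\sum_i\Theta(K_i)\ne\sum_j\Theta(L_j).
\]
\end{theorem}

\begin{remark}
Consequently, $\Theta$ is not the integral against $\mu_{cK}$ of any
integrable density that depends invariantly on the germ of the boundary, even
a discontinuous one or one of infinite order. The proof uses group homology,
in the manner of the theory of scissors congruences \cite{Dupont}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:dissect}]
Let $\cZ$ be the free abelian group on $\co$, and extend $\Theta$ to it
additively. The \emph{degree} of $z=\sum a_i[h_i]$ is $\sum a_i$. Its
\emph{germ} $z_u$ is the corresponding element of the free abelian group on
germs of functions at $u$. We say that $z$ \emph{vanishes on} a set if
$z_u=0$ at each point of the set. The set of all $u$ with $z_u=0$ is open.

For a triangulation of $S$ by spherical simplices and $0\le p\le m$,
consider the chains $\sum_\sigma\sigma\otimes z_\sigma$. The sum runs over
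the $p$-simplices, each with a chosen orientation, and $z_\sigma\in\cZ$ is
taken modulo the elements vanishing on the closed simplex $\sigma$. Let
$C_p$ be the direct limit of these groups under subdivision. Put
$C_n=B\otimes\cZ\cong\cZ$, where $B$ is regarded as an $n$-cell whose
boundary is the sum of the positively oriented $m$-simplices. The action of
$SL(n)$ on $S$ preserves spherical simplices and the orientation. So the
usual boundary gives a complex of $SL(n)$-modules
\begin{equation}\label{eq:complex}
C_n\xrightarrow{\partial}C_m\xrightarrow{\partial}\cdots
\xrightarrow{\partial}C_0\xrightarrow{\deg}\Z\to0 .
\end{equation}

\begin{lemma}
The sequence \eqref{eq:complex} is exact.
\end{lemma}

\begin{proof}
We first describe a cutoff. Let $z=\sum a_i[h_i]$ have degree zero and let
$\chi:S\to[0,1]$ be smooth. For large $N$, all functions in
\[
z^\chi=\sum_ia_i\sum_{l=0}^{N-1}\Big(\big[1+\tfrac{l+\chi}N(h_i-1)\big]
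-\big[1+\tfrac lN(h_i-1)\big]\Big)
\]
belong to $\co$, since they are $C^2$-close to the segments from $1$ to
$h_i$. If $\chi=1$ near $u$, the sum telescopes and $z^\chi_u=z_u$. If
$\chi=0$ near $u$, or if $z_u=0$, then $z^\chi_u=0$.

The complex $C_*$ is the direct sum of two subcomplexes. In the first, all
coefficients are multiples of $[1]$. This is the cellular complex of a ball,
so it is exact when augmented. In the second, all coefficients have degree
zero. We must show that a cycle $\xi=\sum\sigma\otimes z_\sigma$ of the
second kind, of dimension $p\le m$, is a boundary.

Fix a triangulation in which $\xi$ is a cycle. Let $0\le l\le p$, and
suppose that each $z_\sigma$ vanishes on all faces of $\sigma$ of dimension
less than $l$. This is vacuous for $l=0$. We will subtract a boundary so
that the same holds for the faces of dimension $l$. After the step $l=p$,
the cycle is zero.

Let $\tau$ be an $l$-simplex. Let $W$ be the group of degree zero elements
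vanishing on $\partial\tau$, and $W_0$ the subgroup of those vanishing on
$\tau$. The cells containing $\tau$, including $B$, span a quotient of the
cellular complex of the ball. Up to a shift, this quotient is the augmented
complex of the link of $\tau$, which is a sphere, with one top cell
attached. It is acyclic and free, so it stays acyclic with coefficients in
$W/W_0$.

The $z_\sigma$ with $\sigma\supset\tau$ form a cycle in this complex. Hence
there are $y_\rho\in W$, indexed by the $(p+1)$-cells $\rho\supset\tau$,
such that the coefficients of $\xi-\partial\sum\rho\otimes y_\rho$ on all
$\sigma\supset\tau$ vanish on $\tau$. The points of $\tau$ at which some
$y_\rho$ has a nonzero germ form a compact subset of
$\tau\setminus\partial\tau$. Choose $\chi$ equal to one near this set and
supported in the open star of $\tau$. Then $y_\rho^\chi$ has the same germs
as $y_\rho$ on $\tau$. So the coefficients of
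\[
\xi-\partial\sum_\rho\rho\otimes y_\rho^\chi
\]
on all $\sigma\supset\tau$ also vanish on $\tau$. No germ has changed on any
other simplex of dimension at most $l$, since these simplices miss the open
star of $\tau$. Treating the $l$-simplices one after another completes the
step.
\end{proof}

Let $\omega=\sum c_I\omega_I$ and $\beta=\sum c_I\beta_I$. By Borel
\cite{Borel63}, $SL(n)$ has a torsion-free discrete subgroup $\Gamma$ such
that $\Gamma\backslash\cP_1$ is a closed manifold. The form $\omega$ is
nonzero. It is harmonic, since it and its Hodge dual are invariant and hence
closed. So it has a nonzero integral over some integral $n$-cycle of
$\Gamma\backslash\cP_1$.

Lift a smooth triangulation of this manifold to $\cP_1$, and let $F_*$ be
the simplicial chain complex of the lift. It consists of free
$\Z\Gamma$-modules. Lifting the cycle, we obtain $c\in F_n$ with
\begin{equation}\label{eq:cycle}
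\int_c\omega\ne0,\qquad \partial c=\sum_a(A_a-1)b_a,
\qquad A_a\in\Gamma,\quad b_a\in F_m .
\end{equation}
As $F_*$ is free and \eqref{eq:complex} is exact, there is a
$\Gamma$-equivariant chain map $\psi:F_p\to C_p$, $0\le p\le n$, which
preserves the augmentation. Put $z=\psi(c)\in\cZ$. We claim that
\begin{equation}\label{eq:period}
\Theta(z)=\int_c\omega .
\end{equation}

Let $\mathcal D_*$ be the complex of compactly supported currents on
$\cP_1$. It contains $F_*$, and it is exact when augmented to $\R$, because
$\cP_1$ is contractible. For $p\le m$, the rule
$\pi(\sigma\otimes[h_K])=(\hat Q_K)_*\sigma$ defines an equivariant chain
map $C_p\to\mathcal D_p$. It is well defined because $\hat Q_K(u)$ depends
only on the germ of $h_K$ at $u$. Both $\pi\psi$ and the inclusion preserve
the augmentation. By freeness and exactness, there are equivariant maps
$s:F_p\to\mathcal D_{p+1}$, $p\le m$, with
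$\pi\psi-\mathrm{id}=\partial s+s\partial$. Therefore
\[
\Theta(z)=\langle\pi\partial z,\beta\rangle
=\langle\partial c+\partial s\partial c,\beta\rangle
=\int_c\omega+\sum_a\langle(A_a-1)\,sb_a,\omega\rangle .
\]
The last sum is zero since $\omega$ is invariant, and \eqref{eq:period}
follows.

It remains to read off the dissection. Write $z=\sum[K_i]-\sum[L_j]$. By
\eqref{eq:cycle}, $\partial z=\sum(A_a-1)\psi(b_a)$. We expand the
$\psi(b_a)$ and remove negative signs by means of
$-(A-1)x=(A^{-1}-1)Ax$. After relabeling, we have in $C_m$
\[
\sum_i\partial B\otimes[K_i]+\sum_a\sigma_a\otimes[N_a]
=\sum_j\partial B\otimes[L_j]+\sum_aA_a(\sigma_a\otimes[N_a]),
\]
with $N_a\in\co$ and positively oriented $m$-simplices $\sigma_a$.

Pass to a common triangulation. Over each closed $m$-simplex, the two sides
give two lists of support functions whose germs at each point agree up to a
permutation. By compactness, after a fine subdivision a single permutation
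works on each simplex. Hence the boundaries $\partial K_i$ together with the
patches $X_{N_a}(\sigma_a)$ dissect into the same patches as the boundaries
$\partial L_j$ together with the patches $A_aX_{N_a}(\sigma_a)$. Add to both
collections the rest of each $\partial N_a$. It follows that the families
$(K_i,N_a)$ and $(L_j,N_a)$ have equidecomposable boundaries. Their sums of
$\Theta$ differ by $\Theta(z)$, which is nonzero by \eqref{eq:cycle} and
\eqref{eq:period}.
\end{proof}

\end{document}
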